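\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,upgreek,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Len}{\mathrm{Len}}
\newcommand{\TGeo}{\mathrm{TGeo}}
\newcommand{\TCD}{\mathrm{TCD}}
\newcommand{\TMCP}{\mathrm{TMCP}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ts}{\uptau}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ev}{\mathsf{e}}
\newcommand{\bpi}{\boldsymbol{\pi}}
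\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{Timelike Ricci bounds below Lipschitz regularity by optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a globally hyperbolic Lorentzian metric of Sobolev class $W^{1,q}_\loc$ on an $n$-manifold, where $q\geq 25n/4$. We show that a distributional lower bound on its timelike (Bakry--\'Emery--)Ricci curvature implies the full timelike curvature-dimension condition with sharp constants. Nothing is assumed about branching or about the causal character of maximizers. Earlier work required $g$ to be locally Lipschitz and, without a nonbranching hypothesis, did not reach the full condition.

The main ingredient is an a priori bound on the redshift along maximizing geodesics. It comes from a monotonicity formula in which the Ricci bound replaces the missing bound on the Christoffel symbols.
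\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background}
Let $(M,g)$ be a globally hyperbolic spacetime of dimension $n\geq 2$. For smooth $g$, McCann \cite{Mc} and Mondino--Suhr \cite{MS} characterized the energy condition
\begin{equation}\label{eq:intro}
\Ric_g\geq K\quad\text{in all timelike directions}
\end{equation}
by convexity of an entropy along optimal transports. Cavalletti--Mondino \cite{CM} turned this into a definition for nonsmooth spaces: the timelike curvature-dimension condition (TCD), and its weaker relative, the timelike measure-contraction property (TMCP). We use Braun's versions \cite{Br}, which carry the sharp distortion coefficients.

Condition \eqref{eq:intro} also has a distributional meaning whenever $g$ is continuous with locally square integrable derivatives \cite{GT}. In Riemannian signature, Mondino--Ryborz \cite{MR} identified distributional and synthetic bounds in this generality, up to a volume growth condition. Less is known for spacetimes.
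\begin{itemize}
\item Braun--Calisti \cite{BC} derived TMCP from \eqref{eq:intro} for $g\in C^1$, and TCD for $g\in C^{1,1}$.
\item Braun--S\'alamo Candal \cite{BS}, using the approximation of \cite{CGHKS}, extended this to locally Lipschitz $g$. They obtain TMCP in general, and TCD if timelike geodesics are assumed not to branch.
\item Mondino--Ryborz--S\"amann \cite{MRS} proved a weak entropic TCD condition for locally uniform limits of smooth, uniformly globally hyperbolic metrics obeying \eqref{eq:intro}, assuming that the maximizers of the limit have a causal character.
\end{itemize}

\subsection*{Objective}
We remove the nonbranching hypothesis and go below Lipschitz regularity.

The second task meets a known obstacle. Maximizers of Lipschitz metrics are either timelike or null \cite{GL,LLS}. By contrast, the metrics of Chru\'sciel--Grant \cite{CG} have points at positive time separation which no timelike curve connects. Their coefficients are built from $|u|^\lambda$ with an arbitrary $\lambda\in(0,1)$, so such examples exist in $W^{1,q}_\loc$ for every finite $q$. Thus even the geodesics along which TCD is formulated must be produced from the curvature bound. (Synthetic bounds alone do not exclude causal pathologies \cite{GS}.) Sobolev metrics also appear in the singularity theorem of \cite{KRSV}, where $L^p$-bounds on the curvature allow one to gain a derivative by changing coordinates. Here only the one-sided bound \eqref{eq:intro} is available.

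\subsection*{Results}
We state the unweighted case with $K=0$; see Theorems \ref{th:tcd} and \ref{th:causal} for the general one. Let $\ts$ be the time separation of $g$.

\begin{theorem}\label{th:intro}
Let $g\in W^{1,q}_\loc$, $q\geq 25n/4$, be globally hyperbolic and satisfy \eqref{eq:intro} distributionally with $K=0$. Then $(M,g,\vol_g)$ satisfies $\TCD_p(0,n)$ for every $p\in(0,1)$. Moreover, $\ts^2$ is locally Lipschitz on $M^2$, and every maximizer of positive length is Lipschitz as a function of proper time.
\end{theorem}

In dimension four the hypothesis reads $g\in W^{1,25}_\loc$. The theorem covers all $C^1$ and Lipschitz metrics, for which it strengthens the conclusions of \cite{BC,BS}. As consequences we get TMCP, the sharp Bonnet--Myers inequality, and the sharp Brunn--Minkowski inequality between two sets (Corollary \ref{cor}).

\begin{remark}
For an example which is not Lipschitz, let $1-2/q<a<1$ and $w(x):=-\log(1+|x|^a)$ on $\R^2$. The metric $\mathrm{d}t^2-\mathrm{e}^{2w}|\mathrm{d}x|^2-|\mathrm{d}z|^2$ on $\R\times\R^2\times\R^{n-3}$ is globally hyperbolic, lies in $W^{1,q}_\loc$, and has Ricci tensor $-\Delta w\,|\mathrm{d}x|^2\geq0$.

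We do not claim that $25n/4$ is optimal. We also do not prove nonbranching, uniqueness of optimal couplings, or the converse implication.
\end{remark}

\subsection*{Outline of the proof of Theorem \ref{th:intro}}
As in \cite{BC,BS}, we mollify $g$ and pass to the limit in an entropy inequality. There are three difficulties.

The main one is to keep the maximizers of the mollified metrics away from the light cone. Adding a flat dimension turns them into achronal null geodesics. Given such a curve $c$, we translate it by $v$ in time and by $y$ in the screen directions, and let $\Phi(v,y)$ be the integral of the translated metric evaluated on $\dot c$. The logarithmic redshift along $c$ is $\partial_v\Phi(0,0)/2$. Achronality bounds $\Phi$ from above on $\{v=0\}$. The Ricci bound, tested with observers whose boost depends on the scale, makes $\Phi$ almost subharmonic on thin boxes. Together these facts give a monotonicity formula which bounds $\partial_v\Phi(0,0)$.

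Second, limits of chronological optimal couplings need not be chronological. We enforce this by adding to the cost a small concave term which is singular at the light cone. This replaces the use of nonbranching in \cite{BC,BS}.

Third, the mollified metrics obey the Ricci bound only up to an error which is small in $L^{q/2}$; compare \cite{Ke,BS}. We show that its integral along most transport geodesics is small.

\subsection*{Organization}
Section \ref{sec:prelim} fixes the setting and constructs the approximation. Section \ref{sec:main} states and proves the main results and derives their consequences.

\section{Spacetimes of Sobolev regularity}\label{sec:prelim}

\subsection{Terminology}
Throughout, $M$ is a smooth connected manifold of dimension $n\geq2$, and $h$ is a smooth complete Riemannian metric on it with distance $\mathsf{d}$. We fix a time-oriented Lorentzian metric $g$ of signature $(+,-,\dots,-)$ and a function $V$, both in $W^{1,q}_\loc$ with $q\geq 25n/4$. Set $\m:=\mathrm{e}^{-V}\vol_g$. Lowering $q$, we assume $q=25n/4$. Then $g$ and $V$ are locally H\"older continuous with exponent
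\[
\alpha:=1-n/q=21/25.
\]

A Lipschitz curve is \emph{causal}, resp.\ \emph{timelike}, if its velocity lies a.e.\ in the closed, resp.\ open, future cone. This defines the relations $\leq$ and $\ll$. The time separation $\ts(x,y)$ is the supremum of $\Len_g(\gamma):=\int|\dot\gamma|_g$ over causal curves from $x$ to $y$, and $0$ if there are none. A curve attaining it is a \emph{maximizer}. For a smooth metric, a \emph{maximizing geodesic} means a timelike maximizer, affinely parametrized on $[0,1]$. We write $G\prec G'$ if nonzero $G$-causal vectors are $G'$-timelike.

We assume $g$ to be \emph{globally hyperbolic}: it is non-totally imprisoning and its causal diamonds are compact \cite{Sa}. We use two facts about continuous globally hyperbolic metrics.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} There is a smooth globally hyperbolic metric $\hat g\succ g$ \cite[\S4]{Sa}. Consequently every smooth $G\prec\hat g$ is globally hyperbolic. Every compact set lies in a compact $\hat g$-causally convex set, in which $\hat g$-causal curves have uniformly bounded $h$-length.
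\item\label{F2} Let continuous metrics $G_k$ tend to $g$ locally uniformly, and let equi-Lipschitz $G_k$-causal curves $\gamma^k$ tend to $\gamma$ uniformly. Then $\gamma$ is $g$-causal and $\Len_g(\gamma)\geq\limsup_k\Len_{G_k}(\gamma^k)$.
\end{enumerate}
For a fixed metric, \ref{F2} is in \cite[Thm.~1.5, \S6]{Sa}. The general case follows by applying this to $g+\lambda h$ near $\gamma$ and letting $\lambda\downarrow0$.

\subsection{Approximation}

\subsubsection{Distributional curvature bounds}
Let $K\in\R$ and $N\in[n,\infty)$, and set
\[
\Ric_g^{N,V}:=\Ric_g+\Hess_gV-\frac{\mathrm{d}V\otimes\mathrm{d}V}{N-n}.
\]
If $N=n$, we require $V$ to be constant and omit the last term. With $W:=(g,V)$, this tensor has the coordinate form
\begin{equation}\label{eq:form}
\mathsf{R}[W]=\partial\big(a(W)\,\partial W\big)+b(W)(\partial W,\partial W)
\end{equation}
for smooth $a$ and $b$. It is therefore a tensor distribution. Our curvature hypothesis is
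\begin{equation}\label{eq:ric}
\Ric_g^{N,V}(X,X)\geq K\,g(X,X)\quad\text{in distributions}
\end{equation}
for every smooth timelike vector field $X$. By a partition of unity, it does not matter whether $X$ is defined locally or globally.

\subsubsection{Regularization of the metric}
The next lemma is the Sobolev version of the Friedrichs-type lemmas in \cite{Gr,CGHKS}. Unlike there, the light cones are not narrowed.

\begin{lemma}\label{le:approx}
Assume \eqref{eq:ric}. There are smooth pairs $W_\varepsilon=(g_\varepsilon,V_\varepsilon)$ with $g_\varepsilon\prec\hat g$ such that the following holds on every compact set, for some $C$ and all small $\varepsilon$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $W_\varepsilon\to W$ in $W^{1,q}$, $|W_\varepsilon-W|\leq C\varepsilon^\alpha$, and $|\partial^2W_\varepsilon|\leq C\varepsilon^{\alpha-2}$.
\item There are continuous $f_\varepsilon\geq0$, tending to $0$ in $L^{q/2}$, such that
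\[
g(X,X)\geq C\varepsilon^\alpha|X|_h^2\quad\Longrightarrow\quad
\Ric_{g_\varepsilon}^{N,V_\varepsilon}(X,X)\geq K g_\varepsilon(X,X)-f_\varepsilon|X|_h^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First work in one chart, and let a superscript $\varepsilon$ denote convolution with a standard mollifier $\varrho_\varepsilon$. Put $A:=a(W)$ and $P:=\partial W$. By \eqref{eq:form}, up to terms tending to $0$ in $L^{q/2}$,
\[
\mathsf{R}[W]^\varepsilon-\mathsf{R}[W^\varepsilon]
=\partial\big((AP)^\varepsilon-A^\varepsilon P^\varepsilon\big)+\partial\big((A^\varepsilon-a(W^\varepsilon))P^\varepsilon\big).
\]
At a point $x$, the first summand equals
\[
\int\big(A(x-z)-A^\varepsilon(x)\big)\big(P(x-z)-P^\varepsilon(x)\big)\,\partial\varrho_\varepsilon(z)\dd z.
\]
The two differences have $L^q$-norms $O(\varepsilon)$ and $o(1)$, uniformly in $|z|\leq\varepsilon$. So this summand tends to $0$ in $L^{q/2}$. The second one does too: $A^\varepsilon-a(W^\varepsilon)$ is $O(\varepsilon)$ in $L^q$ and $o(1)$ in $W^{1,q}$, while $\varepsilon\,\partial P^\varepsilon\to0$ in $L^q$.

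Now let $(\chi_i)$ be a locally finite partition of unity with compact supports in charts. Let $W^i$ be the mollification of $W$ in the $i$-th chart at radius $\min\{\varepsilon,\varepsilon_i\}$, and set $W_\varepsilon:=\sum_i\chi_iW^i$. For sufficiently small $\varepsilon_i$, the tensor $g_\varepsilon$ is Lorentzian and $g_\varepsilon\prec\hat g$. Item (i) is standard. In any chart, $\partial^2W_\varepsilon-\sum_i\chi_i\partial^2W^i\to0$ in $L^q$. Hence, up to terms tending to $0$ in $L^{q/2}$,
\[
\mathsf{R}[W_\varepsilon]-\sum_i\chi_i\mathsf{R}[W^i]=\sum_i\chi_i\big(a(W_\varepsilon)-a(W^i)\big)\partial^2W^i.
\]
The last two factors are $O(\varepsilon)$ and $o(1/\varepsilon)$ in $L^q$. Thus
\[
f_\varepsilon:=\Big|\mathsf{R}[W_\varepsilon]-\sum_i\chi_i\mathsf{R}[W]^i\Big|_h\to0\quad\text{in }L^{q/2}_\loc.
\]
If $X\neq0$ is as in (ii) with $C$ large, its constant extension in the $i$-th chart is $g$-timelike on the ball of mollification. Then \eqref{eq:ric} gives $\mathsf{R}[W]^i(X,X)\geq Kg^i(X,X)$. Summing with the weights $\chi_i$ proves (ii).
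\end{proof}

\subsection{Lorentzian optimal transport}
Fix $p\in(0,1)$ and compactly supported probability measures $\mu_0,\mu_1$. A coupling $\pi$ of them is \emph{$\ell_p$-optimal} if it maximizes $\int\ts^p\dd\pi$ among the couplings concentrated on $\{x\leq y\}$. If also $\pi[\{\ts>0\}]=1$, it is \emph{timelike $p$-dualizing}, and $(\mu_0,\mu_1)$ is called \emph{timelike $p$-dualizable} \cite{CM}.

Let $\TGeo$ be the set of continuous $\gamma\colon[0,1]\to M$ with
\[
\ts(\gamma_s,\gamma_t)=(t-s)\,\ts(\gamma_0,\gamma_1)>0\quad\text{for all }s<t,
\]
and put $\ev_t(\gamma):=\gamma_t$. A \emph{timelike optimal plan} is a probability measure $\bpi$ on $\TGeo$ such that $(\ev_0,\ev_1)_\sharp\bpi$ is $\ell_p$-optimal. The curve $\mu_t:=(\ev_t)_\sharp\bpi$ is then a timelike proper-time parametrized $\ell_p$-geodesic.

The R\'enyi entropy of $\mu=\rho\,\m+\mu^\perp$ is $\cS_N(\mu):=-\int\rho^{1-1/N}\dd\m$. For $\kappa<\pi^2$, let $t\mapsto\sigma_\kappa^{(t)}$ solve $u''+\kappa u=0$ with $u(0)=0$ and $u(1)=1$. For $\kappa\geq\pi^2$, set $\sigma_\kappa^{(t)}:=\infty$. The distortion coefficients are
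\begin{equation}\label{eq:coeff}
\tau_{K,N}^{(t)}(s):=t^{1/N}\big(\sigma_\kappa^{(t)}\big)^{1-1/N},\qquad\kappa=\frac{Ks^2}{N-1}.
\end{equation}

\begin{definition}[\cite{Br}]
The triple $(M,g,\m)$ satisfies $\TCD_p(K,N)$ if every timelike $p$-dualizable pair of compactly supported measures $\mu_0=\rho_0\m$ and $\mu_1=\rho_1\m$ admits a timelike optimal plan and a timelike $p$-dualizing coupling $\pi$ such that, for all $t\in[0,1]$ and $N'\geq N$,
\begin{equation}\label{eq:tcd}
-\cS_{N'}(\mu_t)\geq\int\Big[\frac{\tau_{K,N'}^{(1-t)}(\ts(x,y))}{\rho_0(x)^{1/N'}}+\frac{\tau_{K,N'}^{(t)}(\ts(x,y))}{\rho_1(y)^{1/N'}}\Big]\dd\pi(x,y).
\end{equation}
It satisfies $\TMCP(K,N)$ if the same holds for $t<1$, without the second summand, whenever $\mu_1=\delta_{x_1}$ and $\mu_0[I^-(x_1)]=1$.
\end{definition}

\section{Main results and consequences}\label{sec:main}

\subsection{Statements}

\begin{theorem}\label{th:tcd}
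Let $g$ be globally hyperbolic, and let $g,V\in W^{1,q}_\loc$ with $q\geq25n/4$. Assume \eqref{eq:ric} for some $K\in\R$ and $N\in[n,\infty)$. Then $(M,g,\m)$ satisfies $\TCD_p(K,N)$ for every $p\in(0,1)$. In \eqref{eq:tcd} one can take $\pi=(\ev_0,\ev_1)_\sharp\bpi$.
\end{theorem}

\begin{theorem}\label{th:causal}
Under the same hypotheses, the following holds.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The function $\ts^2$ is locally Lipschitz on $M^2$. If $\ts(x,y)>0$, a timelike maximizer joins $x$ to $y$.
\item Every maximizer of positive length has a reparametrization in $\TGeo$. The curves in $\TGeo$ with endpoints in a given compact set are equi-Lipschitz.
\end{enumerate}
\end{theorem}

\subsection{Proofs of Theorems \ref{th:tcd} and \ref{th:causal}}

\subsubsection{Setup and notation}
Set
\[
\alpha':=\frac{\alpha}{2-\alpha},\qquad\theta:=\alpha\Big(1+\frac\alpha2\Big).
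\]
The value of $q$ was chosen so that $\alpha\theta=31311/31250>1$. Fix $\beta\in(1/\theta,\alpha)$. Then $\beta>1/2$, $\alpha(1+\alpha')\geq\theta$, and
\begin{equation}\label{eq:exp}
\min\big\{\beta\theta,\ 1+\alpha-\beta,\ \beta(2+\alpha)+\alpha-2\big\}>1.
\end{equation}
For the last entry, note that $\beta(2+\alpha)>2/\alpha$ and $2/\alpha+\alpha>3$.

For a smooth Lorentzian metric $G$ and a smooth function $U$ on a subset of $\R^d$, a point $x$, and a constant vector $X$, we define the function
\[
\cL_{x,X}:=\big[G^{cd}(x)\,(2\partial_a\partial_cG_{bd}-\partial_c\partial_dG_{ab}-\partial_a\partial_bG_{cd})+2\partial_a\partial_bU\big]X^aX^b.
\]
This is the second order part of $2\Ric_G^{N,U}(X,X)$, with coefficients frozen at $x$. It is invariant under affine changes of coordinates.

\subsubsection{The redshift estimate}

\begin{proposition}\label{pr:red}
Let $W=(G,U)$ be smooth on the unit ball $B_1\subset\R^d$, $d\geq3$. Let $G$ be within $1/100$ of the Minkowski metric in operator norm, and time-oriented by $T:=\partial_0$. Suppose $\|W\|_{C^{0,\alpha}}\leq A$, and that for every ball $B_\delta(x)\subset B_1$,
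\begin{equation}\label{eq:hyp}
\fint_{B_\delta(x)}|\partial W|\leq A\delta^{\alpha-1},\qquad
\fint_{B_\delta(x)}\psi\,\cL_{x,X}\geq-A\delta^{2\alpha-2}
\end{equation}
whenever $X$ is causal at $x$ with $|X|\leq1$, and $\psi\geq0$ is $\delta^{-1}$-Lipschitz and vanishes outside $B_\delta(x)$.

Let $c$ be an affinely parametrized future null geodesic in $B_{1/2}$. Assume it is achronal, i.e.\ no timelike curve in $B_1$ joins two of its points. Then $E:=G(c',T)$ satisfies $\sup E\leq C\inf E$, where $C$ depends only on $d$ and $A$.
\end{proposition}

\begin{proof}
All constants and smallness conditions below depend only on $d$ and $A$. Reparametrize $c$ by $t\in I$ so that $L:=\dot c$ satisfies $G_c(L,T)=1$. Then $|L|\leq2$ and $|I|\leq2$. The geodesic equation gives
\begin{equation}\label{eq:energy}
\frac{\mathrm{d}}{\mathrm{d}t}\log E=\tfrac12(\partial_0G)_c(L,L).
\end{equation}
It suffices to bound the increment of $\log E$ over $I$ when $I$ is compact and short.

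\smallskip
\emph{Step 1. The velocity $L$ is bounded in $C^{0,\alpha'}$.} (For Riemannian geodesics this exponent is due to Lytchak--Yaman \cite{LY}.) On a subinterval $[a,a+\ell]$, let $w$ be the mean of $L$. Put $D:=w-L$, $\cE:=\fint|D|^2$, and $G_0:=G_{c(a)}$. For a small $\lambda>0$, define $\varphi$ and $\sigma$ by $\varphi(a)=0$, $\sigma(a)=0$, and
\[
\dot\varphi=D-\frac{G_0(w,D)}{G_0(w,T)}\,T,\qquad\dot\sigma=\lambda^2(\cE-|D|^2).
\]
Both vanish at $a+\ell$, and $|\varphi|+|\sigma|\leq C\ell\sqrt{\cE}$. We have $G_0(w,\dot\varphi)=0$ and $G_0(D,T)=O(\ell^\alpha)$. Since $G_0$ is negative definite on $T^\perp$, it follows that
\[
G_c(L,\dot\varphi)=-G_0(D,D)+O(\ell^\alpha|D|)\geq c_0|D|^2-C\ell^{2\alpha}
\]
for some $c_0>0$. The curve $x:=c+\lambda\varphi+\sigma T$ has the same endpoints as $c|_{[a,a+\ell]}$. For a fixed small $\lambda$,
\[
G_c(\dot x,\dot x)\geq2\lambda c_0|D|^2-C\ell^{2\alpha}+2\dot\sigma-C\lambda^2|D|^2-C\dot\sigma^2\geq\lambda^2\cE-C\ell^{2\alpha}.
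\]
Replacing $G_c$ by $G_x$ costs at most $C(\ell\sqrt{\cE})^\alpha$. As $x$ is not timelike, we get $\cE\leq C\ell^{2\alpha}+C(\ell\sqrt{\cE})^\alpha$. Hence $\cE\leq C\ell^{2\alpha'}$, and Campanato's criterion gives the claim.

Since $I$ is short, projecting a fixed basis and applying Gram--Schmidt yields a frame $e_1,\dots,e_{d-2}$ of $\{L,T\}^\perp$ along $c$. It satisfies $G_c(e_i,e_j)=-\delta_{ij}$ and is bounded in $C^{0,\alpha'}$. For small $(v,y)\in\R\times\R^{d-2}$, set
\[
\Phi(v,y):=\int_IG_{c+vT+y\cdot e}(L,L)\dd t.
\]
This function is smooth and $\Phi(0,0)=0$. By \eqref{eq:energy}, we have to show $|\partial_v\Phi(0,0)|\leq C$.

\smallskip
\emph{Step 2. For small $|y|$,}
\begin{equation}\label{eq:plane}
\Phi(0,y)+\Phi(0,-y)\leq C|y|^\theta.
\end{equation}
Put $r:=|y|$, $\ell:=r^{1-\alpha/2}$, and $\eta:=r^{1+\alpha/2}$. Then
\[
\eta=\ell r^\alpha=r\ell^{\alpha'},\qquad(r/\ell)^2=r^\alpha,\qquad\eta^\alpha=r^\theta\geq r^{2\alpha}.
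\]
If $|I|\leq2\ell$, the claim is trivial. Otherwise, let $Y$ be the piecewise affine interpolation of $y\cdot e$ with mesh comparable to $\ell$. Then $|Y-y\cdot e|\leq C\eta$ and $|\dot Y|\leq Cr^\alpha$. Hence
\[
k:=G_{c+Y}(L+\dot Y,L+\dot Y)=G_{c+y\cdot e}(L,L)+2G_c(L,\dot Y)+O(\eta^\alpha),
\]
and $|k|\leq Cr^\alpha$. The middle term is odd in $y$, so it suffices to prove $\int_Ik\leq C\eta^\alpha$. The two end pieces of $I$ of length $\ell$ contribute $O(\eta)$. The rest is a union of $O(\eta^{\alpha-1})$ intervals $[a,b]$ of length at most $\eta^{1-\alpha}$. We claim that $\int_a^bk\leq\Lambda\eta$ on each of them, for a large constant $\Lambda$.

Suppose not. Shrinking $[a,b]$, we can arrange that
\[
0\leq\int_a^tk\leq\Lambda\eta=\int_a^bk\quad\text{for all }t\in[a,b].
\]
On $[a-\ell,b+\ell]$, let $\chi$ equal $1$ on $[a,b]$, vanish at both ends, and be affine on the two remaining intervals, which we call ramps. Consider $x:=c+\chi Y+\sigma T$, where $\sigma(a-\ell)=0$ and
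\[
\dot\sigma=\begin{cases}C_1r^\alpha&\text{on the ramps},\\ -k/2+C_2(\Lambda\eta)^\alpha&\text{on }[a,b].\end{cases}
\]
We choose first $C_1$ and $C_2$ large, then $\Lambda\geq1$ with $2C_1+C_2\Lambda^\alpha<\Lambda/2$, and finally $r$ small. Then $|\sigma|\leq\Lambda\eta\leq r$ and $\sigma(b+\ell)<0$.

On the ramps, $|G_c(L,Y)|\leq C\eta$ gives
\[
G_x(\dot x,\dot x)\geq2\dot\sigma-Cr^\alpha-C\dot\sigma^2>0.
\]
On $[a,b]$ we have
\[
G_x(\dot x,\dot x)\geq k+2\dot\sigma-Cr^\alpha|\dot\sigma|-C(\Lambda\eta)^\alpha\geq(2C_2-C)(\Lambda\eta)^\alpha>0.
\]
In both lines, $C$ is independent of $C_1$, $C_2$, and $\Lambda$ once $r$ is small. So $x$ is timelike. Appending a segment in the direction $T$ gives a timelike curve from $c(a-\ell)$ to $c(b+\ell)$, which contradicts achronality. This proves \eqref{eq:plane}.

\smallskip
\emph{Step 3. The function $\Phi$ is almost subharmonic.} Fix a nonzero function $\Theta(s,z)\geq0$ on $\R\times\R^{d-2}$ which is a smooth, nonincreasing, compactly supported function of $s^2+|z|^2$. Put $\psi:=s_+\Theta$. This function is Lipschitz, and its second derivatives are finite measures. For small $\delta$, let
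\[
r:=\delta^\beta,\qquad\Phi_\delta(s,z):=\Phi(\delta s,rz).
\]
We claim that
\begin{equation}\label{eq:sub}
\int\psi\,(\partial_s^2+\beta\Delta_z)\Phi_\delta\dd s\dd z\geq-C\big(r^\theta+\delta^{1+\alpha}r^{-1}+r^{2+\alpha}\delta^{\alpha-2}\big).
\end{equation}

For fixed $t$, we use the affine coordinates $(u,v,y)$ of the point
\[
c(t)+uL(t)+vT+y\cdot e(t).
\]
In them, the wave operator of the constant metric $G_{c(t)}$ is $2\partial_u\partial_v-b\,\partial_u^2-\Delta_y$, where $b:=G_{c(t)}(T,T)$. Let
\[
X:=L(t)+\mu T,\qquad\mu:=\frac{\delta^2}{2\beta r^2}.
\]
This vector is timelike at $c(t)$. With the trace taken with respect to $G_{c(t)}$,
\begin{align*}
\cL_{c(t),X}={}&2(\partial_u+\mu\partial_v)\Big(\partial_vG_{uX}+\partial_uG_{vX}-b\,\partial_uG_{uX}-\sum_i\partial_iG_{iX}\Big)\\
&-(2\partial_u\partial_v-b\,\partial_u^2-\Delta_y)G_{XX}-(\partial_u+\mu\partial_v)^2(\tr G-2U).
\end{align*}
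The terms $\pm2\partial_u\partial_vG_{uu}$ cancel, so every remaining term with $\partial_u\partial_v$ carries a factor $\mu$. Substituting $(u,v,y)=(r\omega,\delta s,rz)$, we obtain
\begin{equation}\label{eq:expand}
\begin{split}
\beta r^2\cL_{c(t),X}={}&(\partial_s^2+\beta\Delta_z)G_{uu}+\partial_\omega\big(\partial_\omega[*]+\partial_s[*]+\partial_z[*]\big)\\
&+\frac\delta r\,\partial_s\partial_z[*]+\frac{\delta^2}{r^2}\big(\partial_s^2[*]+\partial_z^2[*]\big).
\end{split}
\end{equation}
Here each $[*]$, like $G_{uu}$, is a linear combination $B(t)\cdot W$ of the original components of $W$, with $B$ bounded in $C^{0,\alpha'}(I)$.

Let $\xi_1\geq0$ be a smooth bump function on $\R$ of integral one, and $\xi:=\xi_1*\xi_1$. We integrate \eqref{eq:expand} against $\xi(\omega)\psi(s,z)\dd\omega\dd s\dd z$, and then over $t\in I$.

\emph{The left-hand side.} In the original coordinates, $\xi\psi$ is a sum of $O((r/\delta)^{d-1})$ nonnegative $C\delta^{-1}$-Lipschitz functions, each supported in a ball $B_\delta(x_j)$ with $|x_j-c(t)|\leq Cr$. The vector $X':=X+Cr^\alpha T$ is causal at $x_j$. The difference $\cL_{c(t),X}-\cL_{x_j,X'}$ is a combination of second derivatives of $W$ with constant coefficients of size $O(r^\alpha)$. We integrate this difference by parts once and use both parts of \eqref{eq:hyp}. Summing over $j$ shows that the left-hand side is at least $-Cr^{2+\alpha}\delta^{\alpha-2}$.

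\emph{The second line.} Move all derivatives onto $\psi$. The function $\partial_s\partial_z\psi$ has zero mean in $s$, and $W$ oscillates by $O(\delta^\alpha)$ in $s$. So the first term is $O(\delta^{1+\alpha}/r)$. The other two are $O(\delta^2r^{\alpha-2})$, which is smaller because $\delta\leq r$.

\emph{The first line.} For a fixed compactly supported finite signed measure $\nu$ of total mass zero, and $|u|\leq Cr$, put
\[
F_\nu(t,u):=\int B(t)\cdot W\big(c(t)+(u+r\omega)L(t)+\delta sT+rz\cdot e(t)\big)\dd\nu(\omega,s,z).
\]
As $\nu$ has mass zero, $|F_\nu|\leq Cr^\alpha$. If $t,t+u\in I$, then by Step 1 the arguments of $W$ in $F_\nu(t,u)$ and $F_\nu(t+u,0)$ differ by $O(r^{1+\alpha'})$. Therefore
\[
|F_\nu(t,u)-F_\nu(t+u,0)|\leq Cr^{\alpha(1+\alpha')}+Cr^{\alpha+\alpha'}\leq Cr^\theta.
\]
Shifting $t$ produces boundary terms of size $O(r^{1+\alpha})$. Thus
\begin{equation}\label{eq:shift}
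\int_IF_\nu(t,u)\dd t=\int_IF_\nu(t,0)\dd t+O(r^\theta).
\end{equation}
A term $\partial_\omega\partial_\bullet[*]$ in \eqref{eq:expand} contributes $\int\xi_1'(\omega')\int_IF_\nu(t,r\omega')\dd t\dd\omega'$ with $\nu=\partial_\bullet(\xi_1\psi)$. This is $O(r^\theta)$ by \eqref{eq:shift}, since $\int\xi_1'=0$. The main term contributes the same expression with $\xi$ in place of $\xi_1'$, and with $\nu$ the measure $(\partial_s^2+\beta\Delta_z)\psi$ on $\{\omega=0\}$. By \eqref{eq:shift}, it equals the left-hand side of \eqref{eq:sub} up to $O(r^\theta)$. This proves \eqref{eq:sub}.

\smallskip
\emph{Step 4. A monotonicity formula.} Write $\nabla\Theta=-(s,z)\,\Theta_1$, where $\Theta_1\geq0$ is radial. Define
\[
Q(\delta):=\frac1\delta\int\Phi_\delta\,s_+\Theta_1\dd s\dd z.
\]
Differentiating, and integrating by parts on $\{s>0\}$, gives
\begin{align*}
\delta^2Q'(\delta)&=\int\big(s\,\partial_s\Phi_\delta-\Phi_\delta+\beta z\cdot\nabla_z\Phi_\delta\big)s_+\Theta_1\dd s\dd z\\
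&=\int\psi\,(\partial_s^2+\beta\Delta_z)\Phi_\delta\dd s\dd z-\int\Phi_\delta(0,z)\,\Theta(0,z)\dd z.
\end{align*}
By \eqref{eq:plane}, \eqref{eq:sub}, and \eqref{eq:exp}, there are constants $\epsilon,\delta_0>0$ with $Q'(\delta)\geq-C\delta^{\epsilon-1}$ on $(0,\delta_0]$. Hence $Q\leq Q(\delta_0)+C\leq C$ there.

Since $\Phi(0,0)=0$, $\Theta_1$ is even in $z$, and $2\beta>1$, Taylor expansion gives
\[
\lim_{\delta\to0}Q(\delta)=\partial_v\Phi(0,0)\int s_+^2\Theta_1\dd s\dd z.
\]
So $\partial_v\Phi(0,0)\leq C$. Step 3 applies equally to $\psi(-s,z)$, which yields $-\partial_v\Phi(0,0)\leq C$.
\end{proof}

We now apply this to the approximating metrics, allowing their cones to be widened.

\begin{proposition}\label{pr:speed}
Let $k$ be a smooth compactly supported symmetric $2$-tensor, and let $G_\varepsilon:=g_\varepsilon+\varepsilon^\alpha k$. For every compact set there is $\Lambda$ such that, for all small $\varepsilon$, every $G_\varepsilon$-maximizing geodesic $\gamma$ with endpoints in that set satisfies
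\[
\Lambda^{-1}\Len_h(\gamma)\leq|\dot\gamma_t|_h\leq\Lambda\quad\text{for all }t\in[0,1].
\]
\end{proposition}

\begin{proof}
For small $\varepsilon$ we have $G_\varepsilon\prec\hat g$. By \ref{F1}, the curves $\gamma$ stay in a fixed compact set and have bounded $h$-length. Cover this set by the balls $B_{1/4}$ of finitely many charts, in each of which a constant multiple of $g$ is within $1/200$ of the Minkowski metric on $B_2$. We suppress the constant factor.

We first show that $(G_\varepsilon,V_\varepsilon)$ satisfies the hypotheses on $W$ in Proposition \ref{pr:red}, with $A$ independent of $\varepsilon$. Morrey's inequality gives the H\"older bound. H\"older's inequality gives
\begin{equation}\label{eq:morrey}
\fint_{B_\delta(x)}\big(1+|\partial W_\varepsilon|^2+f_\varepsilon\big)\leq C\delta^{2\alpha-2},
\end{equation}
which implies the first part of \eqref{eq:hyp}.

For the second part, let $X$ be future $G_\varepsilon$-causal at $x$ with $|X|=1$. Put $\rho:=\max\{\delta,\varepsilon\}$ and $X':=X+C_0\rho^\alpha T$. For large $C_0$, Lemma \ref{le:approx}(ii) applies to $X'$ on all of $B_\delta(x)$. With \eqref{eq:morrey} it gives
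\[
\fint_{B_\delta(x)}\psi\,\Ric_{g_\varepsilon}^{N,V_\varepsilon}(X',X')\geq-C\delta^{2\alpha-2}.
\]
We drop the terms quadratic in $\partial W_\varepsilon$ and freeze the inverse metric at $x$. By \eqref{eq:morrey} and one integration by parts, this costs $O(\delta^{2\alpha-2})$. Next,
\[
\Big|\fint_{B_\delta(x)}\psi\,\partial^2W_\varepsilon\Big|\leq C\rho^{\alpha-2},
\]
by integration by parts if $\delta\geq\varepsilon$, and by Lemma \ref{le:approx}(i) otherwise. So replacing $(g_\varepsilon,X')$ by $(G_\varepsilon,X)$ costs at most $C\rho^{2\alpha-2}\leq C\delta^{2\alpha-2}$. This proves \eqref{eq:hyp}.

Now we use the classical lift of timelike to null geodesics. The hypotheses pass to $(G_\varepsilon-\mathrm{d}w^2,V_\varepsilon)$ on the unit ball of $\R^{n+1}$ by Fubini's theorem, because causal vectors project to causal vectors. Cut $\gamma$ into a bounded number of pieces, each lying in some $B_{1/4}$ and of $G_\varepsilon$-length at most $1/4$. Lift each piece by taking $w$ to be proper time. The lift is a null geodesic in $B_{1/2}$. It is achronal, since a timelike curve between two of its points would project to a causal curve longer than the corresponding part of $\gamma$.

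On future causal vectors, $G_\varepsilon(\cdot,T)$ is comparable to $|\cdot|_h$. Proposition \ref{pr:red} therefore gives $\max|\dot\gamma|_h\leq C\min|\dot\gamma|_h$, and the claim follows.
\end{proof}

\subsubsection{Uniform convergence}
Let $\ts_\varepsilon$ be the time separation of $g_\varepsilon$.

\begin{lemma}\label{le:conv}
The function $\ts$ is continuous, and $\ts_\varepsilon\to\ts$ locally uniformly on $M^2$. If $\ts(x,y)>0$, a timelike maximizer joins $x$ to $y$.
\end{lemma}

\begin{proof}
Let $(x_\varepsilon,y_\varepsilon)\to(x,y)$. By \ref{F1} and \ref{F2}, $\limsup\ts_\varepsilon(x_\varepsilon,y_\varepsilon)\leq\ts(x,y)<\infty$.

Suppose $\ts(x,y)>0$. By Lemma \ref{le:approx}(i), we can choose $k$ such that $G_\varepsilon\geq g$ as quadratic forms on a compact $\hat g$-causally convex set containing $x$ and $y$. The $G_\varepsilon$-maximizing geodesics from $x$ to $y$ then have speed at least $\ts(x,y)$. They are equi-Lipschitz by Proposition \ref{pr:speed}. By \ref{F2}, applied on every subinterval, a limit curve $\gamma$ satisfies $|\dot\gamma|_g\geq\ts(x,y)$ a.e. So $\gamma$ is a maximizer whose velocities lie in a compact set of timelike vectors.

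We can thus move its endpoints to $x_\varepsilon$ and $y_\varepsilon$ by a perturbation which is small in Lipschitz norm. The new curve is $g_\varepsilon$-timelike, and its length tends to $\ts(x,y)$. Hence $\ts_\varepsilon(x_\varepsilon,y_\varepsilon)\to\ts(x,y)$. Both bounds also hold with $\ts$ in place of $\ts_\varepsilon$, which proves continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:causal}]
(i) Suppose $\ts_\varepsilon(x,y)>0$, and let $\gamma$ be a maximizing geodesic from $x$ to $y$. By the first variation formula, the lower Dini derivative of $\ts_\varepsilon^2$ in a direction $(X,Y)$ is at least
\begin{equation}\label{eq:dini}
2g_\varepsilon(\dot\gamma_1,Y)-2g_\varepsilon(\dot\gamma_0,X).
\end{equation}
Where $\ts_\varepsilon=0$, this derivative is nonnegative. By Proposition \ref{pr:speed}, the continuous functions $\ts_\varepsilon^2$ are therefore locally equi-Lipschitz. Now apply Lemma \ref{le:conv}.

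(ii) Let $x\leq x'\leq y'\leq y$ lie in a fixed compact set, with
\[
l:=\ts(x,y)=\ts(x,x')+\ts(x',y')+\ts(y',y)>0\quad\text{and}\quad\ts(x',y')\leq l/3.
\]
We claim that
\begin{equation}\label{eq:anti}
l\,\mathsf{d}(x',y')\leq C\,\ts(x',y').
\end{equation}
Applied to short subsegments, this proves both assertions in (ii).

We may assume $x'\neq y'$ and, reversing time if necessary, $\ts(y',y)\geq l/3$. Let $y_s$ be the flow line from $y'$ of a fixed smooth future timelike vector field. For small $s>0$, part (i) gives $\ts(y_s,y)\geq\ts(y',y)-Cs/l>0$. The reverse triangle inequality then yields
\[
\ts(x',y_s)\leq\ts(x',y')+Cs/l.
\]
On the other hand, $\ts(x',y_s)>0$. Fix $s'\in(0,s)$. By \eqref{eq:dini} and the lower bound in Proposition \ref{pr:speed}, for small $\varepsilon$ the function $\ts_\varepsilon^2(x',y_\cdot)$ grows on $[s',s]$ at rate at least $C^{-1}\mathsf{d}(x',y')$. Letting $\varepsilon\to0$ and then $s'\to0$, we get
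\[
\ts(x',y_s)^2\geq\ts(x',y')^2+C^{-1}s\,\mathsf{d}(x',y').
\]
Comparing the two displays to first order in $s$ proves \eqref{eq:anti}.
\end{proof}

\subsubsection{Construction of a recovery sequence}
Fix $p\in(0,1)$ and a timelike $p$-dualizable pair of compactly supported measures $\mu_i=\rho_i\m$, $i=0,1$. Take a sequence $\varepsilon_k\downarrow0$. We write $g_k$, $V_k$, $f_k$, and $\ts_k$ for the corresponding objects, and $\m_k:=\mathrm{e}^{-V_k}\vol_{g_k}$. Everything below takes place in a fixed compact set, on which $\mathrm{d}\m_k/\mathrm{d}\m\to1$ uniformly.

Call $\vartheta\in C^\infty((0,\infty))$ \emph{admissible} if $\vartheta'>0>\vartheta''$ and $\vartheta(0):=\vartheta(0+)=-\infty$.

\begin{lemma}\label{le:recovery}
There are admissible functions $\vartheta_k$, probability measures $\mu_{k,i}\leq(1+o(1))\mu_i$, and couplings $\pi_k$ of $(\mu_{k,0},\mu_{k,1})$ with the following properties.
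\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The coupling $\pi_k$ maximizes the integral of $\vartheta_k\circ\ts_k$, and the maximum is finite.
\item A subsequence of $(\pi_k)$ converges weakly to a timelike $p$-dualizing coupling $\pi$ of $(\mu_0,\mu_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\pi$ be timelike $p$-dualizing. Choose $\lambda_j\geq j$ with $\int\mathrm{e}^{-\lambda_j\ts/2}\dd\bar\pi\leq2^{-j}$, and set
\[
\zeta(s):=-\sum_{j\geq1}\mathrm{e}^{-\lambda_js}.
\]
This function is smooth, negative, increasing, and concave on $(0,\infty)$. It satisfies $\zeta(0+)=-\infty$ and $\int\zeta(\ts/2)\dd\bar\pi\geq-1$.

Let $\bar\pi_k$ be the normalized restriction of $\bar\pi$ to $\{\ts_k\geq\ts/2\}$, and let $\mu_{k,i}$ be its marginals. By Lemma \ref{le:conv}, the $\bar\pi$-measure of this set tends to $1$. So $\mu_{k,i}\leq(1+o(1))\mu_i$, and $\int\zeta(\ts_k)\dd\bar\pi_k\geq-2$ for large $k$. Define
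\[
d_k:=\frac1k+\sup_{\pi'}\int\ts_k^p\dd\pi'-\int\ts_k^p\dd\bar\pi_k>0,
\]
where $\pi'$ ranges over the couplings of $(\mu_{k,0},\mu_{k,1})$ concentrated on $\{\ts_k>0\}$. By \ref{F1} and \ref{F2}, weak limits of such couplings are $g$-causal couplings of $(\mu_0,\mu_1)$. Optimality of $\bar\pi$ and Lemma \ref{le:conv} thus give $d_k\to0$.

Put $\vartheta_k(s):=s^p+d_k\zeta(s)$. The cost $\vartheta_k\circ\ts_k$ is upper semicontinuous and bounded above, so a maximizer $\pi_k$ exists. Comparison with $\bar\pi_k$ shows that the maximum is finite, and that
\[
\int\zeta(\ts_k)\dd\pi_k\geq-3,\qquad\int\ts_k^p\dd\pi_k\geq\int\ts_k^p\dd\bar\pi_k-2d_k.
\]
The first inequality gives $\pi_k[\{\ts_k<a\}]\leq3/|\zeta(a)|$ for all $a>0$. Hence every weak limit $\pi$ is concentrated on $\{\ts>0\}$. The second shows that $\pi$ is $\ell_p$-optimal.
\end{proof}

\subsubsection{Displacement semiconvexity}
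We need Jacobian inequalities for admissible costs on smooth spacetimes. The method is that of \cite{CMS,St,Mc,BO}, and general concave costs were studied by Ohanyan--S\'alamo Candal \cite{OS}. We give the proof because we need a pathwise statement without separation assumptions on the supports. Inequality \eqref{eq:ode1} uses the weighted reparametrization of Wylie--Yeroshkin \cite{WY}.

\begin{lemma}\label{le:jac}
There is a probability measure $\bpi_k$ on $g_k$-maximizing geodesics with $(\ev_0,\ev_1)_\sharp\bpi_k=\pi_k$ and $(\ev_t)_\sharp\bpi_k=\rho_{k,t}\,\m_k$ for all $t$. Moreover, there is a measurable function $j_t(\gamma)>0$, smooth in $t\in[0,1]$, with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For each $t$, we have $j_t(\gamma)\geq1/\rho_{k,t}(\gamma_t)$ for $\bpi_k$-a.e.\ $\gamma$, with equality if $0<t<1$.
\item Put $R:=\Ric_{g_k}^{N,V_k}(\dot\gamma,\dot\gamma)$ and $a:=\mathrm{e}^{2V_k(\gamma)/n}$. For $\bpi_k$-a.e.\ $\gamma$, there is a positive concave function $\lambda$ on $[0,1]$ such that, for all $N'\geq N$,
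\begin{align}
(au')'&\leq-aRu/n,&u&:=j^{1/n},\label{eq:ode1}\\
w''&\leq-Rw/(N'-1),&w&:=(j/\lambda)^{1/(N'-1)}.\label{eq:ode2}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $k$ and set $\mathsf{c}:=\vartheta\circ\ts$. This cost is continuous with values in $[-\infty,\infty)$. By the usual perturbation argument, the set $\Gamma:=\operatorname{spt}\pi\cap\{\ts>0\}$, which has full measure, is $\mathsf{c}$-cyclically monotone.

\emph{No crossing.} Let $\gamma$ and $\tilde\gamma$ be maximizing geodesics with endpoint pairs in $\Gamma$ and lengths $l$ and $\tilde l$. Suppose $\gamma_t=\tilde\gamma_t$ for some $t\in(0,1)$. Then
\[
\vartheta(l)+\vartheta(\tilde l)\geq\mathsf{c}(\gamma_0,\tilde\gamma_1)+\mathsf{c}(\tilde\gamma_0,\gamma_1)\geq\vartheta\big(tl+(1-t)\tilde l\,\big)+\vartheta\big(t\tilde l+(1-t)l\big).
\]
Strict concavity forces $l=\tilde l$ and equality throughout. The concatenated curves are then maximizing, hence unbroken. So $\gamma=\tilde\gamma$.

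\emph{Local potentials.} Partition $\Gamma$ into countably many Borel sets, each contained in an open rectangle $O\times O'$ with compact closure in $\{\ts>0\}$. Fix one such piece. Rockafellar's construction \cite[Ch.~5]{Vi} gives a function $\varphi$ on $O$, a supremum of functions $\mathsf{c}(\cdot,y)+\mathrm{const}$, such that
\[
\varphi(x')-\mathsf{c}(x',y)\geq\varphi(x)-\mathsf{c}(x,y)
\]
for all $x'\in O$ and all $(x,y)$ in the piece. The time separation of a smooth globally hyperbolic spacetime is locally semiconvex on $\{\ts>0\}$ \cite[\S3]{Mc}. So $\varphi$ is locally semiconvex. By Alexandrov's theorem, we may assume it is twice differentiable at $x$.

Let $\gamma$ be a maximizing geodesic from $x$ to $y$, of length $l$. By Jensen's inequality, it minimizes
\begin{equation}\label{eq:action}
\sigma\mapsto\varphi(\sigma_0)+\int_0^1\mathsf{L}(\dot\sigma)\dd t,\qquad\mathsf{L}(v):=-\vartheta(|v|),
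\end{equation}
among nearby timelike curves ending at $y$. In a parallel orthonormal frame starting with $\dot\gamma/l$, the fiberwise Hessian of $\mathsf{L}$ at $\dot\gamma$ is the positive definite matrix
\[
S=\operatorname{diag}\big(-\vartheta''(l),\,\vartheta'(l)/l,\dots,\vartheta'(l)/l\big).
\]
The first variation gives $\mathrm{D}\mathsf{L}(\dot\gamma_0)=\mathrm{d}\varphi(x)$, which determines $\dot\gamma_0=:v(x)$. So $\gamma_t=F_t(x):=\exp_x(tv(x))$ is unique, and this defines $\bpi$.

In the above frame, $J_t:=\mathrm{d}F_t(x)$ solves $J''+\mathcal{R}J=0$ with $J_0=\mathrm{Id}$ and $SJ_0'=\Hess\varphi(x)$. Here $\mathcal{R}$ is symmetric, its zeroth row and column vanish, and $\tr\mathcal{R}=\Ric(\dot\gamma,\dot\gamma)$.

The matrix $J_t$ is invertible for $t<1$. Indeed, the second variation of \eqref{eq:action},
\[
\Hess\varphi(Y_0,Y_0)+\int_0^1\big(\langle SY',Y'\rangle-\langle S\mathcal{R}Y,Y\rangle\big)\dd t,
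\]
is nonnegative on piecewise smooth fields with $Y_1=0$. If $J_tz=0$, it vanishes on the field equal to $J_sz$ for $s\leq t$ and to $0$ afterwards. This field is then a minimizer and has no corner, which forces $z=0$.

\emph{Proof of \textnormal{(i)}.} Let $\tilde\rho\leq\rho_{k,0}$ be the density of the first marginal of $\pi$ restricted to the piece. Set
\[
j_t:=\mathrm{e}^{V(\gamma_0)-V(\gamma_t)}\det J_t\,/\,\tilde\rho(\gamma_0).
\]
The area formula applies to $F_t$ on its set of differentiability \cite[3.1.8, 3.2.5]{Fe}. For $t\in(0,1)$, absence of crossing shows that $F_t$ is injective and that different pieces have disjoint images. This gives absolute continuity and equality in (i). For $t=1$, the target is absolutely continuous, so $\det J_1>0$ a.e. Its density is the sum of $1/j_1$ over all preimages in all pieces, which gives the inequality. The case $t=0$ is clear.

\emph{Proof of \textnormal{(ii)}.} The matrix $B:=J'J^{-1}$ solves $B'+B^2+\mathcal{R}=0$. Since $S\mathcal{R}$ and $SB_0$ are symmetric, so is $SB_t$ for all $t$. In particular, $\tr B^2\geq(\tr B)^2/n$. Write $V'$ for the derivative of $V\circ\gamma$. Then $\phi:=\log j$ satisfies $\phi'=\tr B-V'$ and
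\[
\phi''\leq-(\phi'+V')^2/n-R,
\]
which implies \eqref{eq:ode1}.

Symmetry of $SB$ also shows that $B_{0i}B_{i0}\geq0$ and that the block $(B_{ij})_{i,j\geq1}$ is symmetric. Hence $B_{00}'\leq-B_{00}^2$, so $\lambda_t:=\exp\int_0^tB_{00}$ is concave. Moreover, $H:=\tr B-B_{00}$ satisfies $H'\leq-H^2/(n-1)-\Ric(\dot\gamma,\dot\gamma)$. Therefore
\[
(H-V')'\leq-\frac{H^2}{n-1}-\frac{(V')^2}{N-n}-R\leq-\frac{(H-V')^2}{N'-1}-R,
\]
where the term with $N-n$ is absent if $N=n$. As $H-V'=(\log(j/\lambda))'$, this is \eqref{eq:ode2}.
\end{proof}

By Proposition \ref{pr:speed}, the plans $\bpi_k$ are concentrated on $\Lambda$-Lipschitz curves for a fixed $\Lambda$. Define the error along $\gamma$ by
\[
\mathsf{f}_k(t):=\Lambda^2f_k(\gamma_t).
\]
We pass to the subsequence from Lemma \ref{le:recovery}.

\begin{lemma}\label{le:good}
There are sets $\mathcal{G}_k$ with $\bpi_k[\mathcal{G}_k]\to1$ and numbers $\epsilon_k\to0$ such that every $\gamma\in\mathcal{G}_k$ satisfies
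\begin{equation}\label{eq:good}
R\geq K\ts_k(\gamma_0,\gamma_1)^2-\mathsf{f}_k\ \text{ on }[0,1],\qquad\int_0^1\mathsf{f}_k\dd t\leq\epsilon_k.
\end{equation}
\end{lemma}

\begin{proof}
Fix $b>0$. Consider the curves with $\ts_k(\gamma_0,\gamma_1)\geq b$ and $\rho_i(\gamma_i)\leq1/b$ for $i=0,1$. By Lemma \ref{le:recovery}, the lower limit of their $\bpi_k$-measure tends to $1$ as $b\to0$. For large $k$, Lemma \ref{le:approx}(ii) applies to their velocities and gives the first part of \eqref{eq:good}.

The function $a$ in \eqref{eq:ode1} lies between two positive constants independent of $k$. In the variable $s$ with $\mathrm{d}s=\mathrm{d}t/a$, inequality \eqref{eq:ode1} gives $\partial_s^2u\leq Cu+C\mathsf{f}_ku$ on an interval of length comparable to $1$. The maximum principle for $-\partial_s^2+C$ yields
\begin{equation}\label{eq:lower}
\min_{[0,1]}u\geq C^{-1}\min\{u_0,u_1\}-C\int_0^1\mathsf{f}_ku\dd t.
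\end{equation}
By Lemma \ref{le:jac}(i), we have $u_0,u_1\geq(b/2)^{1/n}$ for large $k$. The same lemma, Fubini's theorem, and H\"older's inequality give
\[
\iint_0^1\mathsf{f}_ku\dd t\dd\bpi_k=\Lambda^2\int_0^1\!\!\int f_k\,\rho_{k,t}^{1-1/n}\dd\m_k\dd t\leq\Lambda^2\|f_k\|_{L^n(\m_k)}.
\]
The right-hand side tends to $0$ because $q/2\geq n$. So $\int_0^1\mathsf{f}_ku\dd t=o(1)$ outside a set of vanishing measure. For the remaining curves under consideration, \eqref{eq:lower} bounds $u$ from below in terms of $b$, and hence $\int_0^1\mathsf{f}_k\dd t=o(1)$. A diagonal choice $b=b_k\to0$ finishes the proof.
\end{proof}

\subsubsection{Conclusions}

\begin{proof}[Proof of Theorem \ref{th:tcd}]
By the theorems of Arzel\`a--Ascoli and Prokhorov, a subsequence of $(\bpi_k)$ converges weakly to some $\bpi$, and $(\ev_0,\ev_1)_\sharp\bpi=\pi$. Since $\ts_k\to\ts$ uniformly and $\pi$ is timelike $p$-dualizing, $\bpi$ is a timelike optimal plan from $\mu_0$ to $\mu_1$.

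Fix $t\in(0,1)$, $N'\geq N$, and $\kappa_0\in(0,\pi^2)$. Define $\bar\tau^{(t)}(s)$ as $\tau_{K,N'}^{(t)}(s)$ in \eqref{eq:coeff}, but with
\[
\kappa=\min\{Ks^2/(N'-1),\kappa_0\}.
\]
This is a positive continuous function of $s\geq0$.

Let $\gamma\in\mathcal{G}_k$ and $s:=\ts_k(\gamma_0,\gamma_1)$. By \eqref{eq:ode2} and \eqref{eq:good},
\[
w''+\Big(\kappa-\frac{\mathsf{f}_k}{N'-1}\Big)w\leq0.
\]
The coefficient of $w$ is at most $\kappa_0<\pi^2$. So $w$ dominates the solution of the corresponding equation with the same boundary values. That solution depends continuously on the coefficient in $L^1$. Hence, uniformly on $\mathcal{G}_k$,
\[
w_t\geq(1-o(1))\big(\sigma_\kappa^{(1-t)}w_0+\sigma_\kappa^{(t)}w_1\big).
\]
Since $j^{1/N'}=\lambda^{1/N'}w^{1-1/N'}$ and $\lambda$ is concave, H\"older's inequality gives
\[
j_t^{1/N'}\geq(1-o(1))\big(\bar\tau^{(1-t)}(s)\,j_0^{1/N'}+\bar\tau^{(t)}(s)\,j_1^{1/N'}\big).
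\]
We integrate this over $\mathcal{G}_k$. Using Lemma \ref{le:jac}(i), the bounds $\rho_{k,i}\leq(1+o(1))\rho_i$, and the uniform convergence of $\ts_k$ and $\mathrm{d}\m_k/\mathrm{d}\m$, we get
\begin{equation}\label{eq:final}
-\cS_{N'}\big((\ev_t)_\sharp\bpi_k\big)\geq(1-o(1))\int_{\mathcal{G}_k}\Big[\frac{\bar\tau^{(1-t)}(\ts(\gamma_0,\gamma_1))}{\rho_0(\gamma_0)^{1/N'}}+\frac{\bar\tau^{(t)}(\ts(\gamma_0,\gamma_1))}{\rho_1(\gamma_1)^{1/N'}}\Big]\dd\bpi_k.
\end{equation}

As $\mu_i$ has compact support, $\rho_i^{-1/N'}\in L^1(\mu_i)$. Approximate this function in $L^1(\mu_i)$ by bounded continuous ones. Because $\mu_{k,i}\leq2\mu_i$, the resulting error in \eqref{eq:final} is small uniformly in $k$. Thus the right-hand side converges to the corresponding integral with respect to $\pi$.

On probability measures supported in a fixed compact set, $\cS_{N'}$ is finite and weakly lower semicontinuous \cite[Thm.~29.20]{Vi}. We obtain \eqref{eq:tcd} with $\bar\tau$ in place of $\tau_{K,N'}$. Monotone convergence as $\kappa_0\uparrow\pi^2$ gives \eqref{eq:tcd} for $t\in(0,1)$. In particular, the coefficients are finite $\pi$-a.e., and so \eqref{eq:tcd} is an equality for $t\in\{0,1\}$.
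\end{proof}

\begin{remark}
The size of $q$ was needed only to obtain \eqref{eq:exp}, and through it Proposition \ref{pr:speed}. The rest of the proof works for $q\geq2n$.
\end{remark}

\subsection{Consequences of Theorems \ref{th:tcd} and \ref{th:causal}}
The following deductions are the standard ones of \cite{CM,Br}.

\begin{corollary}\label{cor}
Assume the hypotheses of Theorem \ref{th:tcd}.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item \textnormal{\textbf{Measure contraction.}} The triple $(M,g,\m)$ and its time reversal satisfy $\TMCP(K,N)$.
\item \textnormal{\textbf{Sharp Bonnet--Myers.}} If $K>0$, then $\ts\leq\pi\sqrt{(N-1)/K}$ on $M^2$.
\item \textnormal{\textbf{Sharp Brunn--Minkowski.}} Let $A_0,A_1$ be compact sets of positive measure whose uniform distributions are timelike $p$-dualizable. Let $A_t$ be the set of points $\gamma_t$ with $\gamma\in\TGeo$, $\gamma_0\in A_0$, and $\gamma_1\in A_1$. Let $s$ be the supremum of $\ts$ on $A_0\times A_1$ if $K<0$, and the infimum otherwise. Then for all $t\in(0,1)$ and $N'\geq N$,
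\[
\m[A_t]^{1/N'}\geq\tau_{K,N'}^{(1-t)}(s)\,\m[A_0]^{1/N'}+\tau_{K,N'}^{(t)}(s)\,\m[A_1]^{1/N'}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Apply Theorem \ref{th:tcd} to $\mu_0$ and the uniform distributions on small balls in $I^+(x_1)$ which converge to $x_1$. All couplings of these pairs are chronological, so the pairs are timelike $p$-dualizable. By Theorem \ref{th:causal}, a subsequence of the resulting plans converges to a timelike optimal plan from $\mu_0$ to $\delta_{x_1}$. Drop the second summand in \eqref{eq:tcd} and pass to the limit as after \eqref{eq:final}. The hypotheses are invariant under time reversal.

(ii) Suppose $\ts(x,y)$ exceeds the bound. For the uniform distributions on small balls about $x$ and $y$, the right-hand side of \eqref{eq:tcd} is infinite when $N'=N$ and $t=1/2$. The left-hand side is finite.

(iii) The measure $\mu_t$ is concentrated on the $\sigma$-compact set $A_t$. Jensen's inequality gives $-\cS_{N'}(\mu_t)\leq\m[A_t]^{1/N'}$. Now use \eqref{eq:tcd} and the monotonicity of the coefficients in $s$.
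\end{proof}

\begin{thebibliography}{99}
\bibitem{Br} M.~Braun, \emph{R\'enyi's entropy on Lorentzian spaces. Timelike curvature-dimension conditions}, J. Math. Pures Appl. 177 (2023).
\bibitem{BC} M.~Braun, M.~Calisti, \emph{Timelike Ricci bounds for low regularity spacetimes by optimal transport}, arXiv:2209.03802.
\bibitem{BO} M.~Braun, S.~Ohta, \emph{Optimal transport and timelike lower Ricci curvature bounds on Finsler spacetimes}, arXiv:2305.04389.
\bibitem{BS} M.~Braun, M.~S\'alamo Candal, \emph{Comparison theory for Lipschitz spacetimes}, arXiv:2603.24195.
\bibitem{CGHKS} M.~Calisti, M.~Graf, E.~Hafemann, M.~Kunzinger, R.~Steinbauer, \emph{Hawking's singularity theorem for Lipschitz Lorentzian metrics}, arXiv:2501.18450.
\bibitem{CM} F.~Cavalletti, A.~Mondino, \emph{Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications}, Camb. J. Math. 12 (2024).
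\bibitem{CG} P.~T.~Chru\'sciel, J.~D.~E.~Grant, \emph{On Lorentzian causality with continuous metrics}, Classical Quantum Gravity 29 (2012).
\bibitem{CMS} D.~Cordero-Erausquin, R.~J.~McCann, M.~Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001).
\bibitem{Fe} H.~Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{GS} L.~Garc\'ia-Heveling, E.~Soultanis, \emph{Causal bubbles in globally hyperbolic spacetimes}, arXiv:2207.01392.
\bibitem{GT} R.~Geroch, J.~Traschen, \emph{Strings and other distributional sources in general relativity}, Phys. Rev. D 36 (1987).
\bibitem{Gr} M.~Graf, \emph{Singularity theorems for $C^1$-Lorentzian metrics}, Comm. Math. Phys. 378 (2020).
\bibitem{GL} M.~Graf, E.~Ling, \emph{Maximizers in Lipschitz spacetimes are either timelike or null}, Classical Quantum Gravity 35 (2018).
\bibitem{Ke} C.~Ketterer, \emph{Stability of metric measure spaces with integral Ricci curvature bounds}, J. Funct. Anal. 281 (2021).
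\bibitem{KRSV} M.~Kunzinger, M.~Reintjes, R.~Steinbauer, I.~Vega-Gonz\'alez, \emph{The Hawking singularity theorem for H\"older continuous metrics with $L^p$-bounded curvature}, arXiv:2604.27023.
\bibitem{LLS} C.~Lange, A.~Lytchak, C.~S\"amann, \emph{Lorentz meets Lipschitz}, Adv. Theor. Math. Phys. 25 (2021).
\bibitem{LY} A.~Lytchak, A.~Yaman, \emph{On H\"older continuous Riemannian and Finsler metrics}, Trans. Amer. Math. Soc. 358 (2006).
\bibitem{Mc} R.~J.~McCann, \emph{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. 8 (2020).
\bibitem{MR} A.~Mondino, V.~Ryborz, \emph{On the equivalence of distributional and synthetic Ricci curvature lower bounds}, arXiv:2402.06486.
\bibitem{MRS} A.~Mondino, V.~Ryborz, C.~S\"amann, \emph{Stability of synthetic timelike Ricci bounds under $C^0$-limits and applications to impulsive gravitational waves}, arXiv:2605.03172.
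\bibitem{MS} A.~Mondino, S.~Suhr, \emph{An optimal transport formulation of the Einstein equations of general relativity}, J. Eur. Math. Soc. 25 (2023).
\bibitem{OS} A.~Ohanyan, M.~S\'alamo Candal, \emph{Timelike Ricci curvature lower bounds via optimal transport for Orlicz-type Lorentzian costs}, arXiv:2604.22538.
\bibitem{Sa} C.~S\"amann, \emph{Global hyperbolicity for spacetimes with continuous metrics}, Ann. Henri Poincar\'e 17 (2016).
\bibitem{St} K.-T.~Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006).
\bibitem{Vi} C.~Villani, \emph{Optimal transport. Old and new}, Springer, 2009.
\bibitem{WY} W.~Wylie, D.~Yeroshkin, \emph{On the geometry of Riemannian manifolds with density}, arXiv:1602.08000.
\end{thebibliography}

\end{document}
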